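\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbf E}\nolimits}
\newcommand{\ns}{\mathsf{ns}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\dis}{\mathsf{dis}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\SPACE}{\mathsf{SPACE}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{A PCP Theorem for Non-Signaling Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

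\begin{document}
\maketitle

\begin{abstract}
A $k$-non-signaling proof sees all of the verifier's queries before it answers, and is constrained only to have consistent marginals on sets of at most $k$ positions. Probabilistically checkable proofs (PCPs) that are sound against such proofs were known with polylogarithmically many queries, or with constantly many queries and exponential length. Chiesa, Manohar, and Shinkar conjectured that the PCP theorem itself has a non-signaling analogue. We prove such an analogue: every language decidable in time $T$ has a verifier that uses $O(\log T)$ random bits, reads $O(1)$ bits of the proof, and is sound against $\polylog T$-non-signaling proofs. The locality is optimal up to a polynomial unless $\DTIME(2^n)\subseteq\SPACE(2^{o(n)})$.

Following the approach of Fleming and Yoshida to sensitivity lower bounds, we amplify an inverse-polynomial gap through PCP reductions whose decoders are kept under control. We also obtain non-signaling versions of low-error label cover and of H\aa stad's three-bit PCP.
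\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A PCP verifier is normally analyzed against a proof that is fixed before the queries are chosen. A \emph{$k$-non-signaling} proof is a stronger adversary. It answers each set of at most $k$ queries from a distribution that may depend on the whole set, provided that any two of these distributions agree on their common queries. The parameter $k$ is called the \emph{locality}, and a smaller locality gives the adversary more freedom. Such proofs are exactly the feasible points of the level-$k$ Sherali--Adams relaxation~\cite{SA90}. Soundness against them underlies one-round delegation of computation~\cite{KRR13,KRR14} and hardness of approximating linear programs in small space~\cite{KRR16}.

The best non-signaling proof can be found by linear programming, so the natural target in this setting is deterministic computation. Two unconditional constructions are known for time $T$. The verifier of Kalai, Raz, and Rothblum~\cite{KRR14} has proofs of length $\poly(T)$ and locality $\polylog T$, but it uses $\polylog T$ random bits and $\polylog T$ queries. The verifier analyzed by Chiesa, Manohar, and Shinkar~\cite{CMS19} makes $O(1)$ queries and has locality $O(\log^2T)$, but its proofs have length exponential in $T$.

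The latter authors conjectured that the PCP theorem~\cite{AS98,ALMSS98} has a non-signaling analogue, and the question was taken up in~\cite{JKS20}. To our knowledge, no verifier with logarithmic randomness and constantly many queries was known to be sound at any locality $T^{o(1)}$.

\subsection{Our Contributions}

\subsubsection{The Non-Signaling PCP Theorem}

Our main result achieves the randomness and query complexity of the classical theorem. Throughout, $T=T(n)\ge n$, and a verifier is given the input $x\in\{0,1\}^n$ together with $T$ in binary.

\begin{theorem}\label{thm:main}
Every language $L\in\DTIME(T)$ has a verifier that runs in time $n\cdot\polylog T$, uses $O(\log T)$ random bits, and reads $O(1)$ bits of a proof of length $\poly(T)$, at positions that do not depend on $x$. Moreover, for some $k=\polylog T$:
\begin{itemize}
\item if $x\in L$, then some classical proof is accepted with probability $1$;
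\item if $x\notin L$, then every $k$-non-signaling proof is accepted with probability at most $1/2$.
\end{itemize}
\end{theorem}

In particular, $\mathsf{EXP}$ has polynomial-time verifiers that read $O(1)$ bits and are sound against proofs of polynomial locality.

Jahanara, Koroth, and Shinkar~\cite{JKS20} state the question with locality $O(1)$. We do not achieve this, and for efficient verifiers with Boolean proofs it is very unlikely to be possible. Theorem~\ref{thm:main} with $k=O(1)$ would imply $\mathsf{EXP}=\mathsf{PSPACE}$, and even $k=o(\log T)$ would imply $\DTIME(2^n)\subseteq\SPACE(2^{o(n)})$. We give the short argument in Appendix~\ref{sec:appendix}.

\subsubsection{Low Soundness Error and Max CSPs}

Most applications of the classical theorem go through two-query projection tests with small error. These also exist in the non-signaling setting.

\begin{theorem}\label{thm:lc}
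For every constant $\delta>0$, every $L\in\DTIME(T)$ has a verifier with running time $n\cdot\polylog T$ and randomness $O(\log T)$ that performs a two-query projection test over a constant-size alphabet. It has perfect completeness, and soundness error $\delta$ against $\polylog T$-non-signaling proofs.
\end{theorem}

From this we recover the parameters of H\aa stad's test~\cite{Has01}.

\begin{theorem}\label{thm:3lin}
For every constant $\varepsilon>0$, every $L\in\DTIME(T)$ has a verifier with running time $n\cdot\polylog T$ and randomness $O(\log T)$ that checks the parity of three proof bits. It has completeness $1-\varepsilon$, and soundness error $1/2+\varepsilon$ against $\polylog T$-non-signaling proofs.
\end{theorem}

\begin{corollary}\label{cor:sa}
For every $\varepsilon>0$ there is a constant $C$ such that the following problem is $\mathsf P$-hard under $\mathsf{NC}$ reductions. Given a $\mathsf{3LIN}$ instance of size $N$, decide whether some assignment satisfies a $(1-\varepsilon)$-fraction of the equations, or the Sherali--Adams relaxation of level $\log^CN$ has value at most $1/2+\varepsilon$.
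\end{corollary}

This promise problem is solvable in quasi-polynomial time. The constant $1/2$ is best possible, as it is the value of a random assignment.

\subsection{Proof Overview}

Our starting point is the method of Fleming and Yoshida~\cite{FY24} for proving sensitivity lower bounds. They begin with an information-theoretic lower bound for a tractable problem, where the gap is only inverse polynomial. They then raise the gap to a constant by PCP reductions. The lower bound survives because each reduction comes with a randomized decoder whose output depends on its input in a controlled way.

We use the same plan with a different measure of control. They bound the number of decoded values that one proof symbol can change. We bound the number of proof symbols that one decoded value reads. If this number is $w$, the decoder maps $k$-non-signaling proofs to $\lfloor k/w\rfloor$-non-signaling assignments.

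Our setting has a further requirement. A non-signaling proof need not come from any global assignment, so the \emph{analysis} of a decoder may also look at only $k$ positions at a time. For this reason we do not use the iteration of Dinur~\cite{Din07} on which \cite{FY24} is built. Its analysis uses expansion of the entire constraint graph. In addition, losing a constant factor of locality in each of its logarithmically many rounds would cost a polynomial factor. We amplify the gap in one algebraic step, starting from a 3CNF formula with an inverse-polynomial gap that is essentially due to~\cite{KRR14}.

\paragraph{Arithmetization and composition.}
The proof consists of two low-degree polynomials that satisfy one identity. The verifier checks their restrictions to a random line, using a classical PCP of proximity. A line and its proximity proof occupy only polylogarithmically many bits. The analysis can therefore read all of them and apply classical soundness.

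\paragraph{Local decoding.}
To decode a variable, we read a random line through it and interpolate. Lines through a fixed point are almost never tested, and there is no global polynomial with which to compare them. However, two such lines span a plane, and a typical line in this plane is uniformly distributed. We apply the classical low-degree test inside the plane. This shows that \emph{every} clause is satisfied by the decoded values except with a small constant probability.

\paragraph{Error reduction.}
We condition on most of a sample of tests passing, and decode each variable by a majority over many lines. The bounds of the previous step hold for all non-signaling proofs, and hence also after conditioning. A martingale argument then makes the error of each clause smaller than the initial gap.

\paragraph{Label cover.}
For Theorem~\ref{thm:lc} we use a repetition in the style of Feige and Kilian~\cite{FK94}. We replace every average in its analysis by an average over a sample of constant size. As in~\cite{FY24}, the decoder samples a label from a distribution of votes. This step loses only a constant factor of locality.

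\subsection{Discussions}

\paragraph{The exponent of the locality.}
We obtain locality $\log^CT$ for a constant $C$ that we have not optimized, whereas Appendix~\ref{sec:appendix} gives evidence only for $C\ge1$. Whether $O(\log T)$ suffices remains open. Our decoder reads $\Theta(\log T)$ lines per variable, each with more than $\log T$ points, so reaching this bound would need a different decoder.

\paragraph{Shorter proofs.}
Classical constant-query PCPs can have length $T\cdot\polylog T$~\cite{BS08,Din07}. We do not know whether this is compatible with polylogarithmic locality.

\subsection{Related Work}

Kalai, Raz, and Rothblum~\cite{KRR13,KRR14} introduced two ideas that we use: decoding along lines after conditioning on the verifier's tests, and augmenting a computation with low-degree extensions of its layers. Paneth and Rothblum~\cite{PR17} isolated the intermediate object, a strategy that violates each local constraint with negligible probability; see also~\cite{BHK17}. Our contribution is to produce this object from a verifier with logarithmic randomness and constantly many queries.

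Property testing against non-signaling strategies is studied in~\cite{CMS18,CMS20}. Under an unproved rounding hypothesis, \cite{JKS20} obtain constant locality with exponentially long proofs whose symbols have $\polylog T$ bits. Ito~\cite{Ito10} and Holden and Kalai~\cite{HK20} give space-efficient algorithms for non-signaling games with few provers. Holmgren and Yang~\cite{HY19} show that parallel repetition can fail for non-signaling games with three players. This does not conflict with Section~\ref{sec:lc}, where the locality is allowed to grow.

The sensitivity bounds of~\cite{FY24} have been extended in~\cite{FHY26,YZ26}. The non-signaling model of distributed computing considered in~\cite{FY24} measures locality by distance in a graph, and is different from the model studied here.

\section{Preliminaries}\label{sec:pre}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. For two functions on the same finite domain, $\dist$ is the fraction of points at which they differ. A map into $\F^\ell$ has degree at most $d$ if each component is a polynomial of total degree at most $d$.

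\paragraph{Non-signaling strategies.}
Let $V$ be a set of variables, each with a finite alphabet. A \emph{$k$-non-signaling strategy}, or \emph{$k$-strategy} for short, is a family $\mu=(\mu_S)_{S\subseteq V,\,|S|\le k}$. Here $\mu_S$ is a distribution over assignments to $S$, and its marginal on any $S'\subseteq S$ is $\mu_{S'}$. A $k$-strategy is also a $k'$-strategy for every $k'\le k$.

\paragraph{Constraint satisfaction problems.}
A CSP instance $I$ is a multiset of constraints. We write $\opt(I)$ for the largest fraction of constraints satisfied by an assignment. For $k$ at least the arity, $\ns_k(I)$ is the largest probability with which a $k$-strategy satisfies a random constraint. Our verifiers are non-adaptive, so a verifier and its input define an instance with one constraint per random seed. Randomness $O(\log T)$ means that the seed is uniform in a set of size $\poly(T)$.

A \emph{clause} is a tuple $(u_1,u_2,u_3,c)$ of three Boolean variables, not necessarily distinct, and a string $c\in\{0,1\}^3$. It is satisfied if $u_i$ has value $c_i$ for some $i$. The \emph{Tseitin encoding} of a circuit has a private variable for each gate, clauses defining each gate, and a clause asserting the output. Each of its clauses contains a private variable.

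\paragraph{Classical tools.}
We use two results about ordinary strings and functions.

\begin{theorem}[PCPs of proximity~\cite{BGHSV06,DR06,Din07}]\label{thm:pcpp}
For every constant $\beta>0$ there is a non-adaptive polynomial-time verifier with the following properties. Given a circuit $\Psi$, it uses $O(\log|\Psi|)$ random bits and reads $O(1)$ bits of an input $a$ to $\Psi$ and of a proof of length $\poly(|\Psi|)$. If $\Psi(a)=1$, some proof is always accepted. If $\dist(a,a')>\beta$ for all $a'$ with $\Psi(a')=1$, every proof is rejected with probability at least $1/2$.
\end{theorem}

For $G:\F^m\to\F^\ell$ and $x,y\in\F^m$, let $G_{x,y}:\F\to\F^\ell$ be a map of degree at most $d$ that is nearest to $t\mapsto G(x+ty)$. Ties are broken by a fixed rule. Let $\delta_G(x,y)$ be the distance between these two maps.

\begin{theorem}[Friedl and Sudan~\cite{FS95}]\label{thm:fs}
There is a constant $c_0\ge2$ such that the following holds whenever $|\F|\ge c_0d$. If $G:\F^m\to\F$ satisfies $\delta:=\E_{x,y}\delta_G(x,y)\le1/16$ for independent uniform $x,y$, then $G$ is within distance $2\delta$ of a polynomial of degree at most $d$.
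\end{theorem}

The extension to vector-valued maps is standard.

\begin{lemma}\label{lem:vector}
If $|\F|\ge c_0d$, then every $G:\F^m\to\F^\ell$ is within distance $16\,\E_{x,y}\delta_G(x,y)$ of a map of degree at most $d$.
\end{lemma}
\begin{proof}
Let $\delta=\E\delta_G(x,y)$. We may assume $\delta\le1/16$. For each $a\in\F^\ell$, Theorem~\ref{thm:fs} gives a polynomial $Q_a$ within distance $2\delta$ of $\langle a,G\rangle$. For $t\in\F$, the polynomials $Q_{a+ta'}$ and $Q_a+tQ_{a'}$ are within distance $6\delta<1-d/|\F|$, so they are equal. Hence $Q_a=\langle a,Q\rangle$ for a single map $Q$ of degree at most $d$. At a point where $G\ne Q$, we have $\langle a,G\rangle\ne Q_a$ for at least half of all $a$. Therefore $\dist(G,Q)\le4\delta$.
\end{proof}

\section{Locality-Preserving Reductions}\label{sec:reduction}

This section collects the operations on strategies from which our reductions are built.

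A \emph{$w$-query experiment} draws a random seed, uses it to choose a set $S$ of at most $w$ variables, samples their values from $\mu_S$, and outputs a function of the seed and the values. To run several experiments \emph{together}, we draw their seeds and query the union of their sets once. If the union always has size at most $k$, then under a $k$-strategy each experiment has the same distribution as when it is run alone.

We will use two consequences without comment. First, an inequality between the outputs that holds for every assignment to the union also holds in expectation. Second, independent randomness that plays no part in choosing the queried set is independent of the answers.

\begin{lemma}[Conditioning]\label{lem:condition}
Let $\mu$ be a $(k+w)$-strategy, and let $\mathcal E$ be an event of positive probability in a $w$-query experiment. For $|S|\le k$, query $S$ together with the experiment, and let $\mu'_S$ be the distribution of the values on $S$ conditioned on $\mathcal E$. Then $\mu'$ is a $k$-strategy.
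\end{lemma}
\begin{proof}
Let $S'\subseteq S$. The joint distribution of the experiment and the values on $S'$ is the same whether we query $S$ or $S'$. This remains true after conditioning on $\mathcal E$.
\end{proof}

The next definition plays the role of the recovery procedure in the reductions of~\cite{FY24}.

\begin{definition}
A \emph{$w$-local decoder} from $V'$ to $V$ consists of a random seed and, for each $v\in V$, a $w$-query experiment on $V'$ that uses this seed and outputs a value for $v$.
\end{definition}

\begin{lemma}[Decoding]\label{lem:decode}
A $w$-local decoder turns a $kw$-strategy on $V'$ into a $k$-strategy on $V$.
\end{lemma}
\begin{proof}
To answer $S\subseteq V$, draw the seed and run the experiments of all $v\in S$ together. The outputs on $S'\subseteq S$ have the same distribution as when only the experiments of $S'$ are run.
\end{proof}

Runs of an experiment with independent seeds need not have independent outputs. They nevertheless obey tail bounds if we control the expectation under \emph{all} strategies.

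\begin{lemma}[Repetition]\label{lem:repeat}
Let $X$ be the output of a $w$-query experiment with finitely many outcomes, and let $W\ge w$. Let $X_1,\dots,X_L$ be runs with independent seeds, made together under a $(W+Lw)$-strategy.
\begin{enumerate}
\item If $X\in\{0,1\}$ and $\E X\le p$ under every $W$-strategy, then $\Pr[X_1=\dots=X_L=1]\le p^L$.
\item If $X$ lies in an interval of length $A$ and $\E X\le-\gamma<0$ under every $W$-strategy, then $\Pr[\sum_iX_i\ge0]\le\exp(-2\gamma^2L/A^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on any values of $X_1,\dots,X_{i-1}$. By Lemma~\ref{lem:condition}, $X_i$ is then distributed as $X$ under some $W$-strategy, so its conditional expectation obeys the assumed bound. The first claim follows from the chain rule, and the second from the Azuma--Hoeffding inequality.
\end{proof}

\section{An Inverse-Polynomial Gap for \texorpdfstring{$\mathsf{3SAT}$}{3SAT}}\label{sec:base}

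In this section we construct the formula whose gap will be amplified. The argument is a version of the one in~\cite{KRR14}. We give it in full because we need a formula with a short description.

A \emph{description} of a 3CNF formula on the variable set $\{0,1\}^b$ is a pair $(B,\Lambda)$. Here $B$ is a Boolean formula on $3b+3$ bits, whose size $|B|$ is its number of leaves, and $\Lambda$ is a list of distinct clauses rejected by $B$. The 3CNF formula consists of the clauses accepted by $B$ and the clauses in $\Lambda$.

\begin{lemma}\label{lem:base}
Let $L\in\DTIME(T)$. There are $b,K=O(\log T)$ and $k,\lambda=\polylog T$, independent of $x$, such that the following holds. From $x$ one can compute in time $n\cdot\polylog T$ a description $(B,\Lambda)$ of a formula $\varphi_x$ on $\{0,1\}^b$, with $|B|\le\lambda$, such that:
\begin{itemize}
\item if $x\in L$, then $\varphi_x$ is satisfiable;
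\item if $x\notin L$, then every $k$-strategy violates some clause with probability greater than $2^{-K}$.
\end{itemize}
\end{lemma}
\begin{proof}
After increasing $T$ polynomially, we may assume that $T$ is large and that $L$ is decided in time $T$ by a one-tape machine that halts at cell $0$. Let $h$ be the least power of two that is at least $\log T$, and let $m$ be least with $S:=h^m\ge4T$. Then $m\le h$ and $\log S=O(\log T)$. Let $\F$ be the field of size $q=h^3$, with elements written as bit strings. Let $H\subseteq\F$ consist of the strings supported on the first $\log h$ bits. Concatenating these bits identifies $H^m$ with $\mathbb Z_S$.

We run the machine on a cyclic tape of $S$ cells. We encode the content of a cell, including the state if the head is there, as an element of $\F$. This gives configurations $c_0,\dots,c_{S-1}:\mathbb Z_S\to\F$ and a fixed local rule $\Gamma:\F^3\to\F$. The configuration $c_0$ is blank outside cells $0,\dots,n$, and $x\in L$ if and only if $c_{S-1}(0)$ is a fixed symbol $\mathsf{acc}$. Let $P_t:\F^m\to\F$ be the polynomial of individual degree less than $h$ that extends $c_t$.

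\paragraph{The formula.}
For $0\le t<S$ and $y\in\F^m$ we introduce a block $X(t,y)$ of $\log q$ Boolean variables, read as an element of $\F$. Let $(\ell_a)_{a\in H}$ be the Lagrange basis for $H$, and let $y[j\gets a]$ be $y$ with its $j$-th coordinate replaced by $a$. We impose the constraints
\begin{align}
X(t,y)&=\textstyle\sum_{a\in H}\ell_a(y_j)\,X(t,y[j\gets a]) &&(t\ge0,\ y\in\F^m,\ j\in[m]),\label{eq:line}\\
X(t,i)&=\Gamma\big(X(t-1,i-1),X(t-1,i),X(t-1,i+1)\big) &&(t\ge1,\ i\in\mathbb Z_S),\label{eq:step}\\
X(0,i)&=c_0(i) &&(i\in\mathbb Z_S),\label{eq:init}\\
X(S-1,0)&=\mathsf{acc}.\label{eq:acc}
\end{align}
We write the constraints \eqref{eq:init} with $0\le i\le n$ as unit clauses, and these form $\Lambda$. Every other constraint is replaced by the Tseitin encoding of a circuit of size $\poly(h)$ that checks it. If $x\in L$, then $X(t,y)=P_t(y)$ extends to a satisfying assignment.

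A variable is named by a type, a pair $(t,y)$, and an index within its block or circuit. For \eqref{eq:line}, the type includes $j$. Names thus have $b=O(\log T)$ bits. The circuit of a constraint is determined by its type and, for \eqref{eq:line}, by $y_j$. Hence every clause outside $\Lambda$ follows one of $\poly(h)$ templates, and the name of its private variable identifies the constraint. Matching a given template is a conjunction of $\poly(h)$ tests on the three names and the signs. Each test compares a substring with a constant, or checks that two substrings are equal or differ by one modulo $S$. These tests have formulas of size $\poly(h)$, and the disjunction over all templates gives $B$.

\paragraph{The gap.}
Let $x\notin L$ and $K=3\log S$. Suppose that a $k$-strategy violates each clause with probability at most $2^{-K}=S^{-3}$. We take $k=\poly(h)$ large enough for all the experiments below. By a union bound over its clauses, each of the constraints \eqref{eq:line}--\eqref{eq:acc} fails with probability at most $\xi:=\poly(h)S^{-3}$.

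Call $(t,y)$ \emph{wrong} if $X(t,y)\ne P_t(y)$. For each $t$, draw $K$ fresh uniform points $y'\in\F^m$, and let $\mathcal G_t$ be the event that $(t,y')$ is wrong for none of them. We first show that, for every $t$ and every fixed $y$,
\begin{equation}\label{eq:fingerprint}
\Pr[\mathcal G_t\text{ and }(t,y)\text{ is wrong}]\le\xi':=2^{-K}+Kmq\xi .
\end{equation}
Draw a uniform $y'$, and let $y^j$ take its first $j$ coordinates from $y'$ and the others from $y$. For each $j\in[m]$, read the blocks at time $t$ on the line through $y^{j-1}$ in direction $j$. Call this run \emph{misleading} if $(t,y)$ is wrong, $(t,y')$ is not wrong, and \eqref{eq:line} holds along each of the $m$ lines.

In a misleading run there is a $j$ such that the $j$-th line carries a polynomial of degree less than $h$ that differs from $P_t$ at $y^{j-1}$ and agrees with it at $y^j$. For fixed $j$, this event involves only the $j$-th line, whose position does not depend on $y'_j$. It therefore has probability at most $h/q$. So a run is misleading with probability at most $mh/q\le1/2$, under every strategy whose locality allows one run. By Lemma~\ref{lem:repeat}, $K$ runs are all misleading with probability at most $2^{-K}$. Adding the probability that one of the $Kmq$ constraints on their lines fails gives \eqref{eq:fingerprint}.

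Now fix $t\ge0$, and let $\mathcal G_{-1}$ be the sure event. Let $a_j$ be the maximum of $\Pr[\mathcal G_{t-1}\text{ and }(t,y)\text{ is wrong}]$ over the points $y$ with at most $j$ coordinates outside $H$. By \eqref{eq:step} and \eqref{eq:fingerprint}, or by \eqref{eq:init} when $t=0$, we have $a_0\le3\xi'+\xi$. By \eqref{eq:line}, we have $a_j\le ha_{j-1}+\xi$. It follows that $a_m\le h^m(a_0+\xi)$, and hence
\[
\Pr[\neg\mathcal G_t]\le\Pr[\neg\mathcal G_{t-1}]+KS(3\xi'+2\xi).
\]
Since $x\notin L$, the pair $(S-1,0)$ is wrong whenever \eqref{eq:acc} holds. Using \eqref{eq:fingerprint} once more, we obtain
\[
1-\xi\le\Pr[\neg\mathcal G_{S-1}]+\xi'\le KS^2(3\xi'+2\xi)+\xi'\le\frac{\poly(h)}{S},
\]
which is false for large $T$.
\end{proof}

\section{PCPs and Locality}\label{sec:pcp}

We now prove an amplification theorem that applies to any 3CNF formula.

\begin{theorem}\label{thm:amplify}
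There are constants $\varepsilon_0,C,\lambda_0>0$ and a verifier with the following properties. It is given a description $(B,\Lambda)$ of a formula $\varphi$ on $\{0,1\}^b$ and a number $\lambda$ with $\max\{\lambda_0,b,|B|\}\le\lambda\le2^b$. It runs in time $(1+|\Lambda|)\poly(\lambda)$ and uses $O(b)$ random bits. It reads $O(1)$ bits of a proof of length $2^{O(b)}$, at positions determined by $b$, $\lambda$, and the random bits. Moreover:
\begin{enumerate}
\item If $\varphi$ is satisfiable, then some classical proof is always accepted.
\item Let $k\ge3$ and $K\ge1$. If some $kK\lambda^C$-strategy is rejected with probability at most $\varepsilon_0$, then there is a $k$-strategy that violates each clause of $\varphi$ with probability at most $2^{-K}$.
\end{enumerate}
\end{theorem}

We construct the verifier in Sections~\ref{subsec:arith} and~\ref{subsec:compose}, and the decoder in Sections~\ref{subsec:decode} and~\ref{subsec:error}. Theorem~\ref{thm:main} follows in Section~\ref{subsec:final}.

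\subsection{Arithmetization}\label{subsec:arith}

We use the standard arithmetization of $\mathsf{3SAT}$~\cite{BFLS91}, with the vanishing certificate of~\cite{BS08}. The parameters are chosen afresh. Let $h$ be the least power of two that is at least $\lambda$, and set
\[
m=\lceil b/\log h\rceil\le h,\qquad d=6h^2,\qquad q=h^3 .
\]
Let $\F$ be the field of size $q$, let $H\subseteq\F$ have size $h$, and let $Z(t)=\prod_{a\in H}(t-a)$. We take $\lambda_0$ large enough that $q\ge\max\{c_0,8\}\cdot d$. We identify $H$ with $\{0,1\}^{\log h}$, and regard variables as points of $H^m$ by padding their names with zeros. We write $z\in\F^{3m}$ as $(z^1,z^2,z^3)$ with $z^i\in\F^m$, and denote its coordinates by $z_1,\dots,z_{3m}$.

For each $c\in\{0,1\}^3$ we define a polynomial $\Phi_c$ whose value at $z\in H^{3m}$ is $1$ if $(z^1,z^2,z^3,c)$ is a clause of $\varphi$, and $0$ otherwise. First conjoin $B$ with the test that the padding bits vanish, which gives a formula with at most $2h$ leaves. Replace each input bit by the univariate polynomial of degree less than $h$ that extracts it on $H$, and arithmetize the gates. Then add the Lagrange indicator of each point $z$ with $(z,c)\in\Lambda$. The result has degree at most $3h^2$ and can be evaluated in time $(1+|\Lambda|)\poly(\lambda)$. We write $\Phi=(\Phi_c)_c$.

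The proof will encode two tables, $f:\F^m\to\F$ and $g=(g_{c,j}):\F^{3m}\to\F^{24m}$. They are meant to have degree at most $d$ and to satisfy, at every $z\in\F^{3m}$,
\begin{equation}\label{eq:identity}
\Phi_c(z)\prod_{i=1}^3\big(f(z^i)-c_i\big)=\sum_{j=1}^{3m}Z(z_j)\,g_{c,j}(z)\qquad\text{for all }c\in\{0,1\}^3 .
\end{equation}
Such tables exist if $\varphi$ is satisfiable. Let $f$ extend a satisfying assignment and have individual degree less than $h$. The left side of \eqref{eq:identity} then has degree at most $3h^2+3mh\le d$ and vanishes on $H^{3m}$. Divide it by $Z(z_1),\dots,Z(z_{3m})$ in turn, and let $g_{c,j}$ be the quotients. The remainder has individual degree less than $h$ and vanishes on $H^{3m}$, so it is zero.

\subsection{Composition}\label{subsec:compose}

Let $\Enc$ be an explicit binary linear code with message space $\F^{24m}$, length $\poly(\lambda)$, and relative distance at least an absolute constant $\kappa>0$~\cite{Jus72}. Shorter vectors are padded with zeros before encoding. The proof has one \emph{block} of bits for each entry of $f$ and of $g$, meant to contain its encoding.

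For $z,y\in\F^{3m}$, the \emph{view} at $(z,y)$ has five rows of $q$ blocks, indexed by $t\in\F$. Four rows come from the proof. They are the blocks for $f(z^i+ty^i)$, for $i=1,2,3$, and the blocks for $g(z+ty)$. The fifth row is $\Enc(\Phi(z+ty))$, which the verifier can compute itself. Let $\Psi_{z,y}$ be a circuit of size $\poly(\lambda)$ that accepts five rows of blocks if and only if:
\begin{itemize}
\item every block is a codeword;
\item each of the first four rows encodes a map of degree at most $d$ in $t$; and
\item for every $t$, the five encoded values satisfy \eqref{eq:identity} at the point $z+ty$.
\end{itemize}
This circuit does not depend on $\varphi$. For every $(z,y)$, the proof also contains a proximity proof for $\Psi_{z,y}$.

\paragraph{The verifier.}
Choose $z,y\in\F^{3m}$ independently and uniformly. Run the verifier of Theorem~\ref{thm:pcpp} on $\Psi_{z,y}$, the view at $(z,y)$, and its proximity proof. The constant $\beta$ will be fixed in Section~\ref{subsec:error}.

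\medskip
This uses $6m\log q+O(\log\lambda)=O(b)$ random bits and evaluates $\Phi$ at $O(1)$ points. The resource bounds and the first item of Theorem~\ref{thm:amplify} follow.

In the soundness analysis, $f(u)$ and $g(z)$ denote the values obtained by decoding the corresponding block to a nearest codeword, with ties broken by a fixed rule, and discarding the padding. Each value is thus a function of one block. Fix $W=\poly(\lambda)$ large enough to read $q^2$ blocks, or a view together with its proximity proof. In the next three lemmas, we consider an arbitrary $W$-strategy, let $\rho$ be its rejection probability, and put
\[
\eta=\rho+\beta+1/h .
\]
The constants hidden in $O(\eta)$ are absolute. In particular, they do not depend on $\beta$.

\begin{lemma}\label{lem:outer}
For $G\in\{f,g\}$ and independent uniform points $x,y$ of its domain, $\E\delta_G(x,y)=O(\eta)$. Moreover, \eqref{eq:identity} fails at a uniform point with probability $O(\eta)$.
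\end{lemma}
\begin{proof}
Draw $(z,y)$, and read the entire view and its proximity proof. Let $\rho'$ be the rejection probability of the proximity verifier on these strings, so that $\E\rho'=\rho$. Let $\alpha$ be the distance from the view to a nearest string accepted by $\Psi_{z,y}$. Such a string exists because the all-zero string is accepted. Theorem~\ref{thm:pcpp} gives $\alpha\le\beta+2\rho'$.

At most $10q\alpha/\kappa$ of the $5q$ blocks differ from this accepted string in a $\kappa/2$ fraction of their bits or more. Every other block decodes to the value that the accepted string encodes there. Hence each of the first four decoded rows is within distance $10\alpha/\kappa$ of a map of degree at most $d$. Also, \eqref{eq:identity} fails at $z+ty$ for at most a $10\alpha/\kappa$ fraction of the $t\in\F$. Taking expectations proves the lemma, since $(z^1,y^1)$, $(z,y)$, and each point $z+ty$ are uniform.
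\end{proof}

\subsection{Local Decoding}\label{subsec:decode}

Lemma~\ref{lem:outer} concerns uniformly random lines. We now pass to random lines through an arbitrary point.

\begin{lemma}\label{lem:plane}
Let $G\in\{f,g\}$, and let $x$ be any point of its domain. For independent uniform directions $y,y'$,
\[
\E\delta_G(x,y)=O(\eta)\qquad\text{and}\qquad\Pr[G_{x,y}(0)\ne G_{x,y'}(0)]=O(\eta).
\]
\end{lemma}
\begin{proof}
Draw independent uniform directions $v_1,v_2$, and write $v(s)=s_1v_1+s_2v_2$ for $s\in\F^2$. Read the at most $q^2$ blocks that determine the map $G'(s)=G(x+v(s))$ on $\F^2$. Then draw $s,s'\in\F^2$ independently and uniformly. They are linearly independent except with probability $2/q$.

For every fixed linearly independent pair $s,s'$, the vectors $v(s),v(s')$ are independent and uniform. So are $x+v(s)$ and $v(s')$. Since $\delta_{G'}(s,s')=\delta_G(x+v(s),v(s'))$, Lemma~\ref{lem:outer} gives $\E\delta_{G'}(s,s')=O(\eta)$.

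Each outcome of $G'$ is an ordinary function on $\F^2$, and $s,s'$ are independent of it. Let $Q$ be a map of degree at most $d$ nearest to $G'$. Applying Lemma~\ref{lem:vector} to each outcome gives $\E\dist(G',Q)=O(\eta)$.

Let $e(s)$ be the fraction of $t\in\F$ with $G'(ts)\ne Q(ts)$. The point $ts$ is uniform for $t\ne0$, so
\[
\E e(s)\le\E\dist(G',Q)+1/q=O(\eta).
\]
We have $\delta_G(x,v(s))\le e(s)$. Furthermore, if $e(s)<1/3$, then $t\mapsto Q(ts)$ is the unique nearest map of degree at most $d$ on this line, and so $G_{x,v(s)}(0)=Q(0)$. The same holds for $s'$. By Markov's inequality, $G_{x,v(s)}(0)\ne G_{x,v(s')}(0)$ with probability $O(\eta)$.

Finally, condition on $s,s'$ being linearly independent. This increases both bounds by a factor of at most $2$, and gives $(v(s),v(s'))$ the distribution of $(y,y')$.
\end{proof}

For a variable $u\in H^m$ and a direction $y\in\F^m$, define the bit $D(u;y)$ to be $1$ if $f_{u,y}(0)=1$, and $0$ otherwise. It is a function of at most $q$ blocks.

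\begin{lemma}\label{lem:clause}
Fix any clause of $\varphi$. Give each distinct variable $u$ in it the value $D(u;y_u)$, where the $y_u$ are independent and uniform. Then the clause is violated with probability $O(\eta)$.
\end{lemma}
\begin{proof}
Write the clause as $(z^1,z^2,z^3,c)$ with $z\in H^{3m}$. Draw a uniform $y\in\F^{3m}$ and read the view at $(z,y)$. Consider the univariate polynomial
\[
R(t)=\Phi_c(z+ty)\prod_{i=1}^3\big(f_{z^i,y^i}(t)-c_i\big)-\sum_{j=1}^{3m}Z(z_j+ty_j)\,\big(g_{z,y}(t)\big)_{c,j},
\]
which has degree at most $4d\le q/2$. If $R(t)\ne0$, then one of the first four rows differs at $t$ from its nearest polynomial, or \eqref{eq:identity} fails at $z+ty$. This point is uniform for $t\ne0$. By Lemmas~\ref{lem:plane} and~\ref{lem:outer}, the expected fraction of $t$ with $R(t)\ne0$ is $O(\eta)$. This fraction is at least $1/2$ unless $R$ is the zero polynomial. Hence $R(0)=0$ with probability $1-O(\eta)$.

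Since $\Phi_c(z)=1$ and $Z(z_j)=0$ for all $j$, the equation $R(0)=0$ says that $f_{z^i,y^i}(0)=c_i$ for some $i$. Then $D(z^i;y^i)=c_i$. This proves the lemma when the three variables are distinct. If a variable is repeated, use the direction of its first occurrence for all its occurrences. By Lemma~\ref{lem:plane}, this changes one of the three bits with probability $O(\eta)$.
\end{proof}

\subsection{Error Reduction}\label{subsec:error}

\begin{proof}[Proof of Theorem~\ref{thm:amplify}]
It remains to prove the second item. Let $R$ now denote the indicator that one run of the verifier rejects. Let $Y$ be either of the following indicators:
\begin{itemize}
\item for a fixed variable $u$, that $D(u;y)\ne D(u;y')$ for independent uniform $y,y'$;
\item for a fixed clause, that it is violated in the experiment of Lemma~\ref{lem:clause}.
\end{itemize}
By Lemmas~\ref{lem:plane} and~\ref{lem:clause}, there is an absolute constant $C_1$ such that $\E Y\le C_1(\E R+\beta+1/h)$ under every $W$-strategy. Choose $\beta$ and $\lambda_0$ so that $C_1(\beta+1/h)\le1/80$, and set $\varepsilon_0=1/(80C_1)$. Running the two experiments together, with independent seeds, we get
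\begin{equation}\label{eq:drift}
\E[Y-C_1R-1/40]\le-1/80\qquad\text{under every $2W$-strategy.}
\end{equation}

Let $\mu$ be a $kK\lambda^C$-strategy that is rejected with probability at most $\varepsilon_0$. Let $L$ be a sufficiently large constant multiple of $K$. All steps below need locality $O(kLW)$, which $\mu$ has if $C$ is large enough.

Run the verifier $L$ times, and let $\mathcal A$ be the event that at most $2\varepsilon_0L$ runs reject. By Markov's inequality, $\Pr[\mathcal A]\ge1/2$. Let $Y_1,\dots,Y_L$ be runs of $Y$ with fresh independent seeds. If $\mathcal A$ holds and $\sum_iY_i\ge L/20$, then $\sum_i(Y_i-C_1R_i-1/40)\ge0$. Thus \eqref{eq:drift} and Lemma~\ref{lem:repeat} give
\begin{equation}\label{eq:tail}
\Pr\Big[\mathcal A\text{ and }\sum_{i=1}^LY_i\ge L/20\Big]\le e^{-\Omega(L)}.
\end{equation}

\paragraph{The decoder.}
The seed consists of independent uniform directions $y_{u,i}$ for all variables $u$ and all $i\in[16L]$. We call $D(u;y_{u,i})$ the \emph{vote} for $u$ in round $i$. The decoded value of $u$ is the majority vote, with ties broken toward $0$. We apply this decoder to $\mu$ conditioned on $\mathcal A$. By Lemmas~\ref{lem:condition} and~\ref{lem:decode}, the result is a $k$-strategy.

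\paragraph{The votes mostly agree.}
Call $u$ \emph{split} if each of the two values receives at least $4L$ votes. We claim that, under $\mu$,
\begin{equation}\label{eq:split}
\Pr[\mathcal A\text{ and $u$ is split}]\le2e^{-\Omega(L)}.
\end{equation}
Group the first $2L$ votes for $u$ into $L$ consecutive pairs, and let $N$ be the number of pairs whose votes differ. By \eqref{eq:tail}, we have $\Pr[\mathcal A\text{ and }N\ge L/20]\le e^{-\Omega(L)}$.

Permuting the directions permutes the votes and leaves the queried set unchanged. So, given the number of votes for each value, their order is uniformly random. Fix counts for which $u$ is split, and reveal the pairs one at a time. Before each pair, at least $2L$ minority votes and $6L$ majority votes remain. The pair therefore differs with conditional probability at least $2\cdot\frac2{16}\cdot\frac6{16}=\frac3{32}>\frac1{20}$. By the Azuma--Hoeffding inequality, $\Pr[u\text{ is split and }N<L/20]\le e^{-\Omega(L)}$. This proves \eqref{eq:split}.

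\paragraph{The majorities satisfy each clause.}
Fix a clause. Divide the rounds into $16$ groups of size $L$, and apply \eqref{eq:tail} to each group. Together with \eqref{eq:split}, this shows that outside an event of probability $22e^{-\Omega(L)}$, the event $\mathcal A$ implies two things: no variable of the clause is split, and the votes violate the clause in fewer than $L$ rounds.

In that case, fewer than $3\cdot4L+L<16L$ rounds contain a minority vote or violate the clause. In any remaining round the votes equal the majorities and satisfy the clause. Hence the decoded strategy violates the clause with probability at most $44e^{-\Omega(L)}\le2^{-K}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:final}

\begin{proof}
Take $\varphi_x$, $b$, $K$, $k$, and $\lambda$ from Lemma~\ref{lem:base}. By enlarging $\lambda$ and assuming that $T$ is large, we have $\max\{\lambda_0,b\}\le\lambda\le2^b$. Run the verifier of Theorem~\ref{thm:amplify} on $\varphi_x$. It meets the stated resource bounds, its query positions do not depend on $x$, and it has perfect completeness.

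Suppose that $x\notin L$. By Lemma~\ref{lem:base}, no $k$-strategy violates each clause with probability at most $2^{-K}$. Hence every strategy of locality $kK\lambda^C=\polylog T$ is rejected with probability greater than $\varepsilon_0$. Repeat the verifier $\lceil1/\varepsilon_0\rceil$ times, and accept if all runs accept. By Lemma~\ref{lem:repeat}, increasing the locality by a constant makes the soundness error at most $(1-\varepsilon_0)^{1/\varepsilon_0}\le1/2$.
\end{proof}

\section{Label Cover}\label{sec:lc}

A \emph{label cover} instance is a CSP on a bipartite multigraph with left alphabet $\Sigma_U$ and right alphabet $\Sigma_V$. Each edge carries a map $\pi:\Sigma_U\to\Sigma_V$, and is satisfied if $\pi$ sends the left label to the right label.

Let $\varphi$ be a 3CNF formula. An \emph{occurrence} $o$ is a clause together with one of its three slots, and $v(o)$ is the variable in that slot. For integers $s<r$, we define an instance $I_{s,r}(\varphi)$ by describing a random edge. Draw independent uniform occurrences $o_1,\dots,o_r$ and a uniform $s$-subset $J\subseteq[r]$.
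\begin{itemize}
\item The left endpoint is the tuple of the $r$ clauses. Its label chooses, for each clause, one of the seven ways of assigning bits to the three slots that satisfy it.
\item The right endpoint is $(J,(v(o_i))_{i\in J})$. Its label consists of one bit for each $i\in J$.
\item The edge is satisfied if, for each $i\in J$, the left label gives this bit to the slot of $o_i$.
\end{itemize}
If $\varphi$ is satisfiable, then $\opt(I_{s,r}(\varphi))=1$.

\begin{lemma}\label{lem:lc}
For all $\varepsilon,\delta>0$ there are constants $s,r,C$ such that, for every $\varphi$ and every $k\ge3$,
\[
\ns_k(\varphi)\le1-\varepsilon\quad\Longrightarrow\quad\ns_{Ck}(I_{s,r}(\varphi))\le\delta .
\]
\end{lemma}

Fix $s>6/(\varepsilon\delta^2)$, and put $M=r^2$ and $C=M^r+5M$. Below, $o(1)$ denotes a quantity that tends to $0$ as $r\to\infty$, at a rate depending only on $s$. Suppose that a $Ck$-strategy for $I_{s,r}(\varphi)$ has value greater than $\delta$.

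For a tuple $\vec o$ of $r$ occurrences, let $A(\vec o)\in\{0,1\}^r$ be the bits given to their slots by the label of the corresponding left vertex. Two random occurrences $o,o'$ are \emph{linked} if $o$ is uniform and $o'$ is uniform among the occurrences of $v(o)$. Note that $o'$ is then uniform as well. For $0\le j\le s$, draw a uniform $j$-set $J$, and two tuples that are linked in each coordinate of $J$ and independent elsewhere. Define
\[
p_j=\Pr\big[A(\vec o)|_J=A(\vec o\,')|_J\big].
\]

\begin{claim}\label{cla:collision}
We have $p_0=1$ and $p_s\ge\delta^2-1/M$.
\end{claim}
\begin{proof}
The first statement is immediate. For the second, draw the right endpoint of a random edge, and then $M$ independent edges incident to it. Let $Y$ be the fraction of these edges that are satisfied. Then $\E Y^2\ge(\E Y)^2\ge\delta^2$. Two satisfied edges agree on $J$, so $\E Y^2\le p_s+1/M$.
\end{proof}

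For $j<s$, a random \emph{$j$-frame} is drawn as follows. Choose a uniform $j$-set $J$ and a uniform $i\notin J$. For each $l\in J$, let $v_l$ be the variable of a uniform occurrence. Finally, draw $M$ independent \emph{contexts}. A context consists of an occurrence for each coordinate $l\ne i$. These are independent and uniform, subject to having variable $v_l$ when $l\in J$.

Given a frame and a clause $e$, insert $e$ at coordinate $i$ of each context and query the resulting $M$ left vertices. For $a\in\{0,1\}^J$, let $w_a(e)$ be the fraction of contexts in which the slots in $J$ receive the bits $a$. Then $w(e)=(w_a(e))_a$ is a probability vector, so its Euclidean norm is at most $1$. We show that it hardly depends on $e$.

\begin{claim}\label{cla:influence}
For a random $j$-frame and independent uniform clauses $e,e'$, we have $\E\|w(e)-w(e')\|^2=o(1)$.
\end{claim}
\begin{proof}
Define $\hat p_j$ in the same way as $p_j$, except that the two tuples are identical in one uniform coordinate $i\notin J$. Expanding inner products over pairs of contexts gives
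\[
\E\|w(e)-w(e')\|^2=2(\hat p_j-p_j)+O(1/M).
\]
To bound the difference, draw $J$ and $(v_l)_{l\in J}$ as in a frame. For every $l\in[r]$, draw $M$ independent occurrences, subject to having variable $v_l$ when $l\in J$. This gives a grid of tuples indexed by $[M]^r$, and we query all of them. For $\tau\in[M]^r$, let $F(\tau)$ be the standard basis vector indexed by the value of $A|_J$ at $\tau$.

For every outcome, $F$ is an ordinary function on a product space. The functions $F_i=\E_\tau[F\mid\tau_i]-\E_\tau F$ are projections of $F$ onto mutually orthogonal subspaces, so $\sum_i\E_\tau\|F_i\|^2\le1$. Moreover, for independent uniform $\tau,\tau'$,
\[
\E_\tau\|F_i\|^2=\Pr[F(\tau)=F(\tau')\mid\tau_i=\tau'_i]-\Pr[F(\tau)=F(\tau')].
\]
Average this over $i\notin J$ and over the experiment. In each of the two terms, $\tau$ and $\tau'$ have no unforced common coordinate, except with probability $r/M$. When they have none, the two tuples are distributed as in the definitions of $\hat p_j$ and $p_j$, respectively. Hence $\hat p_j-p_j\le1/(r-s)+2r/M=o(1)$.
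\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lc}]
Draw a $j$-frame and an independent uniform clause $e_0$. Independently of both, let $(e,e')$ be any random pair of clauses with uniform marginals. By the Cauchy--Schwarz inequality and Claim~\ref{cla:influence},
\begin{equation}\label{eq:weights}
\E\sum_a\big|w_a(e)w_a(e')-w_a(e_0)^2\big|\le\E\|w(e)-w(e_0)\|+\E\|w(e')-w(e_0)\|=o(1).
\end{equation}
Taking $e,e'$ independent shows that $\E\|w(e_0)\|^2=p_j\pm o(1)$.

From now on, let $e,e'$ be the clauses of two linked occurrences $o,o'$. Let $\Delta_j$ be the probability that two tuples, linked on $J\cup\{i\}$ and independent elsewhere, agree on $J$ but not on $i$. The probability that they agree on $J$ is $p_{j+1}+\Delta_j$, and it also equals $\E\langle w(e),w(e')\rangle\pm1/M$. So \eqref{eq:weights} gives
\[
p_{j+1}+\Delta_j=p_j\pm o(1)\qquad(0\le j<s).
\]
Summing these equations, we find a $j$ with $\Delta_j\le1/s+o(1)$, which we now fix. Summing them from $j$ onward and using Claim~\ref{cla:collision} gives $p_j\ge\delta^2-o(1)$.

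For a clause $e$ and $a\in\{0,1\}^J$, an \emph{$a$-sample for $e$} is drawn as follows. Choose a uniform context among those counted by $w_a(e)$, or the first context if there are none. Output the three bits that its label gives to $e$ at coordinate $i$. This takes at most $M$ queries, and the bits always satisfy $e$. Given the answers, let $\dis_a(o,o')$ be the probability that independent $a$-samples for $e$ and $e'$ give different bits to the slots of $o$ and $o'$. Expanding over pairs of contexts,
\[
\E\sum_aw_a(e)w_a(e')\,\dis_a(o,o')\le\Delta_j+1/M .
\]
Combining this with \eqref{eq:weights}, we get
\[
\E\sum_aw_a(e_0)^2\,\dis_a(o,o')\le\frac1s+o(1),\qquad\text{while}\qquad\E\sum_aw_a(e_0)^2\ge\delta^2-o(1).
\]
The weights $w_a(e_0)^2$ are determined by the frame, the clause $e_0$, and the answers to the $M$ queries for $e_0$. For large $r$, we can therefore fix an outcome of these that has positive probability, and a string $a$, such that the conditional expectation of $\dis_a(o,o')$ is at most $2/(s\delta^2)$. We condition the strategy on these answers.

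The decoder picks, for each variable $v$, a uniform occurrence of $v$. It outputs the bit that an $a$-sample for the corresponding clause gives to this occurrence. This decoder is $M$-local, so Lemmas~\ref{lem:condition} and~\ref{lem:decode} give a $k$-strategy for $\varphi$.

Take a uniform clause and draw one further $a$-sample for it. The sample satisfies the clause. At a uniform slot, it differs from the decoded value with probability at most $2/(s\delta^2)$, because this slot and the occurrence chosen by the decoder are linked. The decoded values therefore violate the clause with probability at most $6/(s\delta^2)<\varepsilon$. Thus $\ns_k(\varphi)>1-\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
For each seed of the verifier in Theorem~\ref{thm:main}, replace its constant-size predicate by a Tseitin encoding. Repeat clauses so that every seed contributes the same number $c=O(1)$ of them. The resulting formula $\varphi$ is satisfiable if $x\in L$. If $x\notin L$, then $\ns_k(\varphi)\le1-1/(2c)$, since a violated predicate forces one of its clauses to be violated. Now apply Lemma~\ref{lem:lc}. Sampling an edge of $I_{s,r}(\varphi)$ takes $r=O(1)$ runs of the original verifier.
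\end{proof}

\section{Max CSPs}\label{sec:csp}

H\aa stad's reduction~\cite{Has01} needs no change. Its decoder reads one table of constant size, and its analysis treats one edge at a time. We repeat the calculation to make this explicit.

\begin{proof}[Proof of Theorem~\ref{thm:3lin}]
Let $\zeta\le\min\{\varepsilon,1/4\}$ be a power of $1/2$. Take the instance from Theorem~\ref{thm:lc} with $\delta<16\zeta\varepsilon^2$. The new proof has an odd function $F_u:\{\pm1\}^{\Sigma_U}\to\{\pm1\}$ for each left vertex $u$, and an odd function $G_v:\{\pm1\}^{\Sigma_V}\to\{\pm1\}$ for each right vertex $v$. Oddness is enforced by storing one bit per antipodal pair.

The verifier draws an edge $(u,v)$ with map $\pi$, and uniform strings $\alpha\in\{\pm1\}^{\Sigma_U}$ and $\gamma\in\{\pm1\}^{\Sigma_V}$. It sets $\alpha'_a=\alpha_a\gamma_{\pi(a)}$ for $a\in\Sigma_U$, and then flips each coordinate of $\alpha'$ independently with probability $\zeta$. It accepts if $F_u(\alpha)F_u(\alpha')G_v(\gamma)=1$. The coordinate functions given by a satisfying labeling are accepted with probability $1-\zeta$.

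The decoder reads all of $F_u$, picks a set $S$ with probability $\widehat F_u(S)^2$, and outputs a uniform element of $S$. The set is nonempty because $F_u$ is odd. Right vertices are decoded in the same way, and different vertices use independent randomness. This decoder is $O(1)$-local.

Fix an edge and the contents of its two tables. Let $\theta$ be the expectation of the tested product. Let $\pi_2(S)$ be the set of labels with an odd number of preimages in $S$. Then
\[
\theta=\sum_S\widehat F_u(S)^2\,\widehat G_v(\pi_2(S))\,(1-2\zeta)^{|S|}.
\]
By the Cauchy--Schwarz inequality and the bound $(1-2\zeta)^{2|S|}\le1/(4\zeta|S|)$,
\[
4\zeta\theta^2\le\sum_{S\ne\emptyset}\frac{\widehat F_u(S)^2\,\widehat G_v(\pi_2(S))^2}{|S|}\le\Pr[\text{the decoded labels satisfy the edge}].
\]
This involves only $O(1)$ proof bits, so we may take expectations under a strategy. If the strategy is accepted with probability at least $1/2+\varepsilon$, then $\E\theta\ge2\varepsilon$. The decoded strategy then has value at least $16\zeta\varepsilon^2>\delta$. By Lemma~\ref{lem:decode}, its locality is smaller by only a constant factor, so Theorem~\ref{thm:lc} implies $x\in L$.
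\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sa}]
Apply Theorem~\ref{thm:3lin} to a language in $\mathsf P$, and list the equation tested for each of the $\poly(n)$ seeds. Repeat the list if necessary so that $N\ge n$. The verifier uses $x$ only to evaluate $\Phi$ at $O(1)$ points. Each evaluation is a sum of $n\cdot\polylog n$ field elements, and each summand is computed in time $\polylog n$ from at most one bit of $x$. Everything else takes time $\polylog n$. Hence all the equations can be produced in $\mathsf{NC}$.
\end{proof}

\appendix

\section{Why Sublogarithmic Locality Is Unlikely}\label{sec:appendix}

This appendix justifies the remarks after Theorem~\ref{thm:main}. The argument is a routine use of the method of~\cite{Ito10,HK20}. It relies on Young's algorithm~\cite{You01}, in the form stated in~\cite{HK20}. Given a system $Ay\le b$, $A'y\ge b'$, $y\ge0$ of size $N$ with nonnegative data, the algorithm uses space $\poly(\log N,1/\zeta)$. It either reports correctly that the system is infeasible, or finds $y\ge0$ with $Ay\le(1+\zeta)b$ and $A'y\ge b'$.

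\begin{proposition}
Suppose that $L$ has a verifier that uses $O(\log T)$ random bits and space $\poly(n,\log T)$, and reads at most $k$ bits of a proof of length $\poly(T)$. If it has perfect completeness and soundness error $1/2$ against $k$-strategies, then $L\in\SPACE(\poly(n,\log T,2^k))$.
\end{proposition}
\begin{proof}
Write proof bits as $\pm1$, and let $\chi_U(a)=\prod_{u\in U}a_u$. We may assume that the verifier always reads at least one bit. For every nonempty set $U$ of at most $k$ positions, introduce variables $y_U^{+1},y_U^{-1}\ge0$. They stand for the probabilities of the two values of $\chi_U$. For $1\le|S|\le k$ and $a\in\{\pm1\}^S$, put
\[
P_{S,a}(y)=2^{-|S|}\Big(1+\sum_{\emptyset\ne U\subseteq S}\big(2y_U^{\chi_U(a)}-1\big)\Big).
\]
The coefficients of the variables in $P_{S,a}$ are nonnegative and sum to less than $2$. Let $\mathsf{Acc}(y)$ be the average, over the seeds, of the sum of $P_{S,a}(y)$ over the accepted answers $a$ to the queried set $S$. The system
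\[
1\le y_U^{+1}+y_U^{-1}\le1,\qquad P_{S,a}(y)\ge0,\qquad\mathsf{Acc}(y)\ge1
\]
has the required form and size $T^{O(k)}$. By Fourier inversion, it is feasible if $x\in L$. We run Young's algorithm with $\zeta=2^{-k-3}$, recomputing entries of the system when they are needed.

Suppose that it finds a solution. Rescale each pair $y_U^{+1},y_U^{-1}$ to have sum $1$. This lowers each variable by at most $\zeta$, so now $P_{S,a}\ge-2\zeta$ and $\mathsf{Acc}\ge1-2^{k+1}\zeta=3/4$. Also, $2y_U^{\chi_U(a)}-1=(y_U^{+1}-y_U^{-1})\chi_U(a)$, so the $P_{S,\cdot}$ are signed measures of mass $1$ with consistent marginals. Hence $\mu_S(a)=\frac34P_{S,a}+\frac14\cdot2^{-|S|}$ is nonnegative and defines a $k$-strategy. It is accepted with probability at least $9/16$, and so $x\in L$.
\end{proof}

Taking $T=2^{\poly(n)}$ and $k=O(1)$ gives $\mathsf{EXP}=\mathsf{PSPACE}$. Taking $T=2^n$ and $k=o(\log T)$ gives $\DTIME(2^n)\subseteq\SPACE(2^{o(n)})$.

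\end{document}
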